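\documentclass[a4paper,onecolumn,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Reach}{\operatorname{Reach}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}

\title{A Threshold Theorem for Dissipative Quantum Computation\\ and Ground State Preparation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dissipative quantum algorithms need neither a clock nor a prescribed initial state, but their known error guarantees require the noise to vanish as the problem grows. We prove that dissipative computation and dissipative ground state preparation both have a constant noise threshold. For every quantum circuit we construct a time-independent, nearest-neighbour Lindbladian on a two-dimensional lattice, with fixed local dimension and unit rates. From any initial state, and under any local perturbation weaker than a fixed constant, the system reaches the encoded output of the circuit in polynomial time and holds it at all later times. The perturbation may be coherent, time-dependent and non-Markovian, and it acts on the control registers as well as the data. For a Hamiltonian encoded in a local $n$-qubit stabiliser code of distance $d$, we obtain ground space overlap $1-\varepsilon-O(ne^{-\Omega(d)})$ at constant noise rate. The earlier bound for the dissipative quantum eigensolver needs noise rate $O(d/n)$ and has exponent $O(d^2/n)$. The price is a polynomial number of qubits.
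\end{abstract}

\section{Introduction}

The threshold theorem says that noisy components can carry out arbitrarily long quantum computations~\cite{AB08,AGP06}. It assumes a controller that decides which operation happens when, and that controller is not subject to the noise. Dissipative quantum computation (DQC), introduced by Verstraete, Wolf and Cirac~\cite{VWC09}, has no controller. A fixed Lindbladian drives every initial state towards a steady state from which the answer can be read. The same idea prepares ground states of frustration-free Hamiltonians~\cite{VWC09,Kraus08}, and the dissipative quantum eigensolver (DQE) extends it to arbitrary Hamiltonians~\cite{Cubitt23}. Such processes recover from any single error. Whether they can withstand a constant rate of errors on every qubit is a much harder question.

Purcell, Rajput and Cubitt~\cite{PRC25} studied this question for both tasks. For Hamiltonians encoded in a geometrically local $n$-qubit stabiliser code of distance $d$, they gave a version of DQE whose error under depolarising noise of rate $\delta$ is governed by
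\begin{equation}\label{eq:prc}
\exp\Big[-\frac2n\Big(\frac{d+1}{4D_R}-n\delta\Big)^2\Big],\qquad\text{provided}\quad \delta\le\frac{d+1}{4nD_R}.
\end{equation}
Here $D_R$ is the depth of syndrome extraction, and the classical control is noiseless. For computation, they showed that the construction of~\cite{VWC09} is no more robust than the unprotected circuit (see also~\cite{ZRR25}). They proved that it tolerates perturbations of order $1/(NS^3\log S)$ for $S$ gates on $N$ qubits, and left the resilience of other circuit-to-Lindbladian maps open. In both results the tolerated noise tends to zero with the size of the problem. This is also true of the later translation-invariant encodings of~\cite{DCST26}, whose error bound contains a term $\delta\cdot\poly(n)$. General stability theorems for local observables require rapid mixing~\cite{CLMP15}.

A separate line of work removes parts of the controller from fault-tolerant schemes. Local decoders with thresholds have been constructed using synchronous updates~\cite{BDL24}, or noiseless classical cells~\cite{SBL26}. Pattison, Haah and Preskill~\cite{PHP26} give a two-dimensional processor that starts from any state, using a noiseless global clock and a stream of external instructions. The work closest to ours is that of D\"unnweber, Styliaris and Trivedi~\cite{DST26}. They prove a threshold for a translation-invariant cellular automaton in two dimensions, with synchronous updates and a suitably encoded initial state. They outline a continuous-time version for unitary jump noise. They leave open its proof, its extension to general perturbations, and the construction of a stable fixed point that retains the result of a computation. Drechsler, Oreg and Aharonov~\cite{DOA26} obtain quantum memories from periodically driven Lindbladians, and stress the difficulty of passing to time-independent ones.

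Two questions therefore remain. (1)~Can the steady state of a time-independent local Lindbladian hold the output of an arbitrary computation under noise of constant strength? (2)~Can dissipative ground state preparation have a constant threshold, with an error exponent linear in the code distance? We answer both affirmatively.

In Section~\ref{sec:ft} we prove a general threshold theorem (Theorem~\ref{thm:threshold}). It applies to any two-dimensional process that reaches a target subspace from every initial state, whatever the order of its local updates. Such a process can be compiled, with polylogarithmic overhead, into a Lindbladian that does the same under arbitrary weak local perturbations.

In Section~\ref{sec:dqc} we apply this to computation (Theorem~\ref{thm:dqc}). A circuit of size $S$ gives a Lindbladian on $S^2\,\mathrm{polylog}(S/\varepsilon)$ sites, which holds the encoded output with error $\varepsilon$ at all times after $S^2\,\mathrm{polylog}(S/\varepsilon)$. In Section~\ref{sec:dqe} we apply it to ground states (Theorem~\ref{thm:dqe}), and replace \eqref{eq:prc} by $O(ne^{-\Omega(d)})$ at constant noise rate. Unlike the algorithm of~\cite{PRC25}, ours has a substantial qubit overhead. Unlike the automaton of~\cite{DST26}, it is not translation invariant.

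The proof uses hierarchical self-simulation, an idea due to Cirel'son and G\'acs~\cite{Cirelson78,Gacs01}, together with the level reduction method of~\cite{AGP06}. It also uses classical tools from distributed computing: self-stabilising token passing~\cite{Dijkstra74}, resource allocation in a fixed order~\cite{Lynch81}, and counters that wait for one another~\cite{CFG92}. The new ingredient is a simulation of one asynchronous quantum process by another of the same kind, which suppresses faults and recovers locally from any state. Under sparse faults it may stall but never acts wrongly, and it is required to make progress only in the gaps between faults. No level of the hierarchy ever needs a clock.

Appendix~\ref{app} fixes notation and states the two results on stabiliser codes that we use.

\section{Fault-Tolerant Dissipative Processes}\label{sec:ft}

We work with two models. Lattice processes have small nearest-neighbour rules and are the physical model. Guarded networks have rules that can inspect many classical registers at once, which makes fault tolerance easy to arrange. Section~\ref{sec:impl} implements a network by a lattice process, so that each fault damages only $O(1)$ registers. Section~\ref{sec:protect} protects a lattice process by a network. Section~\ref{sec:res} iterates the two steps.

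A constant is called \emph{absolute} if it does not depend on the number of faults that one level is designed to tolerate. Distances are in the maximum norm.

\subsection{Processes and Executions}

Let $\mathsf G$ consist of the Hadamard, $\pi/8$ and CNOT gates and the reset of a qubit to $|0\rangle$.

\begin{definition}\label{def:process}
A \emph{lattice process} $\cP$ on a rectangle $\Lambda\subset\mathbb Z^2$ has $w$ qubits on each site. Each edge $e$ carries a channel $\Phi_e$ on its two endpoints, given by a $\mathsf G$-circuit of at most $w'$ gates. The Lindbladian of $\cP$ is
\[
\cL_\cP=\sum_e(\Phi_e-\id).
\]
The absolute constants $w$ and $w'$ are fixed in Lemma~\ref{lem:layout}.
\end{definition}

Thus $\cL_\cP$ is purely dissipative, and applies each $\Phi_e$ at the times of an independent Poisson process. Until Section~\ref{sec:res} we let an adversary choose these times.

\begin{definition}\label{def:exec}
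Divide $[0,T]$ into unit \emph{slots} $0,\dots,T-1$. A \emph{cell} is a pair $(x,k)$ of a site and a slot. Let $F$ be a set of cells, called \emph{faulty}. An \emph{execution} of $\cP$ with fault set $F$ consists of an arbitrary initial vector and a finite, time-ordered sequence of events of two kinds.
\begin{enumerate}[(i)]
\item A \emph{firing} of $e$ applies one Kraus operator of $\Phi_e$.
\item A \emph{corruption} of $x$ applies an arbitrary linear operator to $x$. It may occur in slot $k$ only if $(x,k)\in F$.
\end{enumerate}
Each edge must fire at least once in every slot in which neither endpoint is faulty. We write $\Reach_T(\cP,F)$ for the span of the final vectors of all such executions. We say that $\cP$ \emph{settles} in a subspace $\cG$ in time $T$ if $\Reach_T(\cP,\emptyset)\subseteq\cG$.
\end{definition}

There is no upper limit on the number of events in a slot. Since $\Reach_T$ is a subspace, we may expand any operator in a basis, or insert a resolution of the identity, and treat each term separately. In particular, registers that are measured whenever they are used may be assumed to have definite values.

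\begin{definition}
A \emph{guarded network} $\cN$ on $\Lambda$ consists of registers and rules, each \emph{housed} at a vertex. A register is a qubit or a classical variable. A rule is a $\mathsf G$-circuit that \emph{uses} some registers housed within distance $2$ of it, and measures its classical inputs and outputs. It \emph{writes} at most five of these registers. The others must be classical, and it only reads them. The network has \emph{size} $\sigma$ if $\sigma$ bounds the size of each register and circuit and the number of registers and rules at each vertex. An execution of $\cN$ is a time-ordered sequence of firings and corruptions, during which the classical registers have definite values.
\end{definition}

Both simulations are proved with the following lemma. In it, a ``register'' is a register of a network or a site of a lattice process.

\begin{lemma}\label{lem:cut}
Let a vector on the registers of a process or network be given by a tensor network. Suppose that this contains disjoint pieces, called \emph{transactions}, each of which has a date and equals a Kraus operator of a rule. Regard the output as a last transaction, dated $T$, that uses every register. Call two consecutive transactions on a register $x$ \emph{linked} if the $x$-output of the first is passed unchanged to the $x$-input of the second. Then the vector is a linear combination of final vectors of event sequences of the following form. The firings are the transactions, and there is one corruption of $x$ for each unlinked pair on $x$, at any time we choose between the two dates.
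\end{lemma}

\begin{proof}
Insert a resolution of the identity on every leg of a transaction that is not part of a link. In each term, the rest of the tensor network contracts to a scalar. An unlinked pair on $x$ is now joined by an operator $|a\rangle\langle b|$ on $x$. The first input on each register is a basis vector, and these form the initial vector.
\end{proof}

\subsection{From Guarded Networks to Lattice Processes}\label{sec:impl}

We first need a way to run a list of gates in order. A \emph{thread} is a list of \emph{steps} $1,\dots,m$, with flags $c_0\in\{1,2\}$ and $c_1,\dots,c_m\in\{0,1,2\}$. A step is a gate of $\mathsf G$, a swap, a controlled swap, or idle. It may have a \emph{guard}, which is a condition on flags of another thread. The thread has one elementary rule that sets $c_0$ to $1$, and one that changes $c_m=1$ to $c_m=2$. For each $1\le i\le m$ it has an elementary rule acting on $(c_{i-1},c_i)$ by
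\begin{equation}\label{eq:thread}
\begin{aligned}
(1,0)&\to(1,1) &&\text{if the guard of step $i$ holds, performing step $i$},\\
(1,2)&\to(2,0),\\
(c,c')&\to(c,0) &&\text{if } c\ne1 .
\end{aligned}
\end{equation}
A flag string is \emph{legal} if it has the form $1^a0^{a'}$ with $a\geq1$, or $1^a20^{a'}$ with $a\geq0$. A \emph{lap} begins when step $1$ is performed from $10\cdots0$. The steps are then performed in order, after which the symbol $2$ travels back. The lap ends at $20\cdots0$.

\begin{lemma}\label{lem:thread}
Suppose that the flags are not corrupted and that each elementary rule fires in every slot. Then from any configuration, and whatever the guards do, the thread is legal after $m$ slots and remains legal.
\end{lemma}

\begin{proof}
Let $c_0\cdots c_j$ be the longest legal prefix. Rules acting within it keep it legal. If $j<m$ then $c_j\ne1$, since a string of ones remains legal when any symbol is appended. So rule $j+1$ leaves $c_j$ alone and sets $c_{j+1}=0$, which lengthens the prefix. Hence $j$ never decreases, and it increases in every slot until it reaches $m$.
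\end{proof}

The \emph{$M$-fold blow-up} of $\Lambda$ replaces each vertex by an $M\times M$ square of sites. Distances on it are measured between the corresponding vertices of $\Lambda$.

\begin{lemma}\label{lem:layout}
Consider threads in which each qubit is used by $O(1)$ steps, and each step interacts with the flags of at most one step of another thread, its partner. Assign the steps and qubits to vertices of $\Lambda$, at most $M$ to a vertex, with partners at the same vertex. Suppose that consecutive steps, and each step and its qubits, are within distance $4$. Then, after inserting $O(M)$ unguarded steps around each step, the threads are realised by a lattice process on the $M$-fold blow-up. Each site carries parts of $O(1)$ threads, and $w$ and $w'$ are absolute.
\end{lemma}

\begin{proof}
Give each qubit and each step its own point on the diagonal of its square, with partners sharing a point. A thread travels between points by inserted steps, with one new flag for each lattice edge it crosses. It moves first along a row and then along a column. To perform a step, it fetches each operand by swaps along a private track of qubits, acts, and undoes the swaps. It then travels by idle steps to the point of its next step.

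Each point is an endpoint of $O(1)$ journeys. Each row or column contains one point per square, and each journey spans $O(1)$ squares. So $O(1)$ journeys visit each site. Every elementary rule now acts on one site or one edge, and $O(1)$ of them are assigned to each edge $e$. Let $\Phi_e$ be their composition.
\end{proof}

The first hypothesis is easy to meet for qubits private to one thread. We swap such a qubit into a fresh one after each use, and back to its original place at the end of the lap.

We now implement a network $\cN$. Colour the vertices by their coordinates modulo $5$. Order the registers first by colour, and then arbitrarily within each vertex. Whenever a rule $e$ uses a register $x$, we provide a \emph{dock} $(x,e)$ of the same size as $x$. There are two kinds of thread.
\begin{itemize}
\item The \emph{server} of $x$ holds the content of $x$, and visits in turn the rules $e$ that use $x$. If $e$ writes $x$, the server swaps the content into the dock, performs an idle \emph{leave} step, and swaps the content back. If $e$ only reads $x$, the server overwrites the dock with a copy in the computational basis and performs a leave step. The server is \emph{at station $e$} when the two flags of that leave step read $(1,0)$.
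\item The \emph{client} of $e$ first performs an idle \emph{wait} step for each register that $e$ uses, in increasing order. It then swaps the docks into a private workspace, resets its ancillas, runs the circuit of $e$, and swaps the docks back. It \emph{claims} $x$ while the first of the two flags of its wait step for $x$ equals $1$.
\end{itemize}
Each wait step is the partner of the corresponding leave step, and they interact in three ways. The client may pass the wait step only if the server is at station $e$. The server may leave only if the client does not claim $x$. Finally, when the rule of the wait step makes the move $(1,2)\to(2,0)$, which ends the claim, it also performs the leave step if the server is at station $e$. We call this a \emph{kick}. It stops a fast client from keeping the server forever. A kick is a forward move of the server, so Lemma~\ref{lem:thread} is unaffected.

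Let $\cP'$ be the lattice process given by Lemma~\ref{lem:layout}. Its decoder $\cD_1$ measures the flags. It then completes the remaining steps of each legal client that has passed all its waits, and afterwards those of each legal server, ignoring guards. It outputs the contents of the servers, measuring the classical ones.

The \emph{keepers} of $x$ are its server and the clients that write $x$. A site is \emph{charged} to $x$ if it carries part of a keeper of $x$. Each site is charged to at most $b$ registers, where $b$ is absolute. Put $R=200$.

\begin{proposition}\label{prop:impl}
There is a $\Theta$, depending only on the size of $\cN$, with the following property. Fix a fault set for $\cP'$. Call $\Theta$ consecutive slots \emph{calm at $v$} if they contain no faulty cell within distance $R$ of $v$. Call a register $x$ housed at $v$ \emph{suspect} at time $\tau$ if there is a time $\tau'$ such that
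\begin{itemize}
\item $\tau'=0$, or $\tau'$ belongs to a faulty cell whose site is charged to $x$, and
\item no interval calm at $v$ lies between $\tau$ and $\tau'$.
\end{itemize}
Then each Kraus operator of $\cD_1$ maps the final vector of any execution of $\cP'$ to a linear combination of final vectors of executions of $\cN$ in which
\begin{enumerate}[(a)]
\item each rule fires in every interval that is calm at its vertex;
\item a register is corrupted only when it is suspect.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Progress.} Suppose that there are no faulty cells within distance $R$ of $v$ for a long time. By Lemma~\ref{lem:thread}, all threads housed within distance $150$ of $v$ soon become legal. Consider increasing chains of registers in which consecutive members are used by a common rule. Such a chain has bounded length. It changes vertex at most $24$ times, so it travels a distance of at most $96$. We show, by induction downwards along chains starting within distance $4$ of $v$, that a server stays at a station for a bounded time.

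Let the server of $x$ be at station $e$. Within two slots, it either leaves or finds that the client claims $x$. In the latter case the client passes its wait for $x$, if it has not already done so, since the server is present. Its remaining waits are for larger registers $x'$. By induction the server of $x'$ reaches station $e$ in bounded time, and it cannot leave while the client is waiting for it. So the client finishes its steps in bounded time, the symbol $2$ returns, and the server of $x$ is kicked. This completes the induction.

The same reasoning bounds every wait of a client. So there is a $\Theta_0$ such that, after the first $\Theta_0$ slots, each thread housed within distance $2$ of $v$ is legal and completes two whole laps in any $\Theta_0$ slots. Put $\Theta=3\Theta_0$.

\emph{Transactions.} A thread is \emph{hit} at time $0$, and whenever a site carrying part of it is faulty. A transaction is a lap of a client that passes its last wait, provided that the client is not hit from the beginning of the preceding lap to the end of this one. A lap completed by $\cD_1$ counts. The date is the moment when the last wait is passed. Whatever a transaction finds in its docks, it applies the circuit of its rule in a private workspace. After expansion it is therefore a Kraus operator of that rule. Every calm interval contains a transaction, which gives (a).

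\emph{Links.} Take consecutive transactions on $x$, dated $\tau_1\le\tau_2$, and suppose that $x$ is not suspect at any time in $[\tau_1,\tau_2]$. By Lemma~\ref{lem:cut}, (b) follows if we show that they are linked.

No keeper is hit in $[\tau_1,\tau_2]$. One calm interval separates $\tau_1$ from all earlier hits of keepers, and another separates $\tau_2$ from all later hits, if there are any. In the three thirds of the first interval, the threads become legal, then the server completes a lap, and then every client using $x$ completes two laps. The second interval lets laps in progress finish. So the server is legal and unhit throughout both transactions and the laps preceding them. Moreover, every lap of a writer of $x$ that passes its last wait in $[\tau_1,\tau_2]$ is a transaction.

Say that a legal, unhit client \emph{holds} $x$ from when it passes its wait for $x$ until its claim ends. During this period the server is at that client's station. So holding periods are disjoint. Each contains the date and all the gates of its lap, so the periods are ordered by date. No writer holds $x$ between our two transactions, as it would give a transaction between them. Clients that only read $x$ have access only to copies. Hence the server carries the content of $x$ unchanged from the first transaction to the second.

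It remains to check that a transaction that only reads $x$ sees a correct copy. At the end of its claim in the preceding lap, the server was kicked away. The server made a new copy before returning, and the client did not touch the dock in the meantime.

If the second transaction is the final output, then $\cD_1$ finishes the client that holds $x$, if there is one that has passed all its waits, and the server returns the content. So the two are linked in this case too.
\end{proof}

\subsection{From Lattice Processes to Guarded Networks}\label{sec:protect}

Fix an integer $r$, the number of nearby faulty cells to be tolerated. Put $s=2br$ and $\nu=3s$. Fix a stabiliser code $\mathcal C$ with one logical qubit and distance at least $6\nu+1$. We write $\Enc$ for its encoding isometry and $\Dec$ for a Kraus operator of its ideal decoder, each applied to all the relevant blocks. We begin with a gadget for one channel, assuming for now that its operations are performed in order.

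\begin{lemma}\label{lem:gadget}
For each $\mathsf G$-circuit $\Phi$ on $2w$ qubits there is a list of operations $o_1,\dots,o_P$ on $2w$ blocks of $\mathcal C$ and a workspace of qubits and bits, with the following properties. Each operation writes at most two registers and may read any number of bits. Let $Y$ be a set of at most $s$ registers. Suppose that the operations are performed once each, in order, except that $Y$ may be corrupted at any time and operations writing only in $Y$ may be omitted or misplaced. Then, for any initial state of the workspace, the effect on the blocks is a linear combination of operators
\begin{equation}\label{eq:gadget}
E'\cdot\Enc\cdot A\cdot\Dec\cdot E .
\end{equation}
Here $A$ is a Kraus operator of $\Phi$, and $E$ and $E'$ are Pauli operators of weight at most $\nu$.
\end{lemma}

\begin{proof}
We use the inner code of Lemma~\ref{lem:agp}, which tolerates $\nu$ faults. The gadget has three stages.
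\begin{enumerate}
\item Swap each qubit of each block into the workspace, and encode it in the inner code by a separate circuit.
\item Run the compiled version of the circuit that decodes $\mathcal C$, applies $\Phi$, and encodes in $\mathcal C$ again.
\item Decode each inner block by a separate circuit, and swap the result back.
\end{enumerate}
Ancillas are reset before use. Each workspace qubit is swapped into a fresh one after every gate, so that each register is written by at most three operations.

Stage 2 needs reliable feed-forward. For each measurement outcome $z$ we write $s+2$ layers of $2s+1$ bits. The bits of the first layer are copies of $z$. Each later bit is the majority of the preceding layer. Gates that depend on $z$ read the majority of the last layer. One of the first $s+1$ layers avoids $Y$. In the layer after it all bits outside $Y$ agree, and they agree in every later layer. So all readers obtain the same value, and this value is $z$ if $z\notin Y$. If $z\in Y$, we count the measurement as faulty.

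After expansion in Pauli operators, every deviation is a fault in one of the at most $3s=\nu$ operations that write in $Y$. By Lemma~\ref{lem:agp}, stage 2 acts correctly on the decoded values of the inner blocks. A fault in stage 1 changes the decoded value of only one inner block, so it amounts to an error on one input qubit. Likewise, a fault in stage 3 amounts to an error on one output qubit. This gives \eqref{eq:gadget}.
\end{proof}

Given a lattice process $\cP$, we now define a network $\cN$. Each vertex holds $w$ blocks of $\mathcal C$, and a \emph{pointer} that names one of its edges. To \emph{rotate} a pointer is to move it to the next edge in cyclic order. An edge is \emph{selected} if both its endpoints point to it, so selected edges are never adjacent. Colour the vertices even and odd as on a chessboard. Each odd vertex has a rule that rotates its pointer if the edge it names is not selected.

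Each edge $e$ has the gadget for $\Phi_e$, padded to a common length $P>3br$. It also has \emph{counters} $a_1,\dots,a_P\in\mathbb Z_{P+4}$, one for each operation. These are housed at its even endpoint. A set of counters is \emph{tight} if their values lie in $\{u,u+1\}$ for some $u$.

To \emph{advance} $a_i$ is to increase it by one. If it goes from $i+1$ to $i+2$, the operation $o_i$ is performed in the same firing. When $o_1$ is performed and $e$ is selected, both pointers of $e$ are also rotated. The rule of counter $a_i$, whose current value is $u$, follows the first of these cases whose opening condition holds.
\begin{enumerate}[(C1)]
\item The counters of $e$ are not tight. Let $v$ be their most frequent value, taking the least in a tie. If $u=v-1$, advance. If $u\notin\{v-1,v,v+1\}$, set $a_i=v$.
\item The counters of $e$ lie in $\{0,1\}$ and $e$ is not selected. Set $a_i=0$.
\item The counters of $e$ lie in $\{u,u+1\}$. Advance, unless $u=0$ and an edge adjacent to $e$ has a nonzero counter.
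\end{enumerate}
In all other situations the rule does nothing. Each rule writes at most five registers, and the size of $\cN$ depends only on $r$.

Call $e$ \emph{resting} when a majority of its counters are $0$, and \emph{active} when a majority lie in $\{2,\dots,P+2\}$. A \emph{run} of $e$ starts at the first active moment after a resting one. It ends at the next resting moment, or at the final time.

The decoder $\cD_2$ treats the edges in four rounds of disjoint edges. On each active edge it performs, in increasing order of $i$, those $o_i$ with $a_i\le i+1$. It then decodes the blocks of $\mathcal C$ and discards everything else.

The next lemma makes no assumption about when rules fire.

\begin{lemma}\label{lem:safe}
Suppose that the counters of $e$ are all zero at some moment, and that afterwards corruptions are confined to a set $B$ of at most $br$ registers. Call the counters outside $B$, and their operations, \emph{honest}. Call $e$ \emph{busy} if an honest counter is nonzero. Then from that moment on:
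\begin{enumerate}[(a)]
\item Honest operations occur only in runs. Each finished run performs each of them once, in order. The edge is busy during a run.
\item If an adjacent edge satisfies the same hypothesis, the two are never both busy.
\item If a run is unfinished at the final time, then either it is complete after $\cD_2$, or neither it nor $\cD_2$ performs an honest operation of $e$. In the second case we disregard the run.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the honest counters are tight. There are more than $2br$ of them, so some value occurs more than $br$ times. Hence the value $v$ in (C1) is held by an honest counter, and every honest counter lies in $\{v-1,v,v+1\}$. It follows that an honest counter has only two possible moves. It can advance from $u$ while all honest counters lie in $\{u,u+1\}$, or return to $0$ while all lie in $\{0,1\}$. Both moves preserve tightness.

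Once an honest counter reaches $2$, the honest counters must therefore go once round the cycle. They all reach each value before any of them passes it, so the honest operations occur once each and in order. The honest counters are a majority. Thus $e$ is resting when they all equal $0$, and active when they all equal $2$. Conversely, if $e$ is resting or active, then some honest counter has a value of the corresponding kind. This proves (a).

When $e$ becomes busy, an honest counter advances while all honest counters are $0$. This cannot happen by (C1), since the value $v=1$ would be held by an honest counter. So it happens by (C3), at a moment when no adjacent edge is busy. This proves (b).

For (c), if $e$ is active then all honest counters are nonzero, and $\cD_2$ performs exactly the remaining honest operations. Otherwise some honest counter equals $1$, $P+3$ or $0$. In the first case no honest operation has been performed in this run, and in the other two all have been.
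\end{proof}

The next lemma makes no assumption about the initial state. A \emph{round} near $x$ is an interval in which every rule housed within distance $10$ of $x$ fires.

\begin{lemma}\label{lem:live}
There is an $L=O(P)$ with the following property. Suppose that no register housed within distance $10$ of $x$ is corrupted during $L$ consecutive rounds near $x$. Then during these rounds, every edge within distance $2$ of $x$ has all its counters equal to zero at some moment, and afterwards completes a run.
\end{lemma}

\begin{proof}
While the counters of an edge are not tight, they move only to the value $v$ of (C1), which therefore remains the most frequent. A counter that has fired lies in $\{v,v+1\}$. So the counters are tight within one round, and (C2) and (C3) keep them tight.

Tight counters that do not all lie in $\{0,1\}$ progress by at least one value per round. So an edge that stays unselected has all its counters at $0$ within $O(P)$ rounds, and keeps them there. A selected edge stays selected until it performs $o_1$. Meanwhile its neighbours are unselected, so they soon stop blocking it. It therefore performs $o_1$ within $O(P)$ rounds, and its pointers rotate.

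It follows that each odd pointer rotates at least once in every $O(P)$ rounds. Now let an even vertex point to $e$. This pointer stays put until $e$ is selected, which happens within three rotations of the pointer at the other end. Then $e$ performs $o_1$ and the even pointer moves on. So every edge under consideration performs $o_1$ at least once in every $O(P)$ rounds. Three such occasions enclose a moment when all counters are zero, followed by a complete run. The argument involves only registers within distance $10$ of $x$.
\end{proof}

We now combine the two constructions. Let $\cP'$ be the lattice process that implements $\cN$, and let $\cD=\cD_2\circ\cD_1$. Put
\[
R_1=R+10,\qquad U=(r+1)\big((L+2)\Theta+1\big).
\]
The decoder $\cD$ has bounded depth, and its light cones have radius at most $R_1$. Divide a duration of $U(T+4)$ slots into \emph{epochs} of $U$ slots, numbered $-4,\dots,T-1$. The \emph{zone} of a cell $(x,k)$ of $\cP$ is the set of cells of $\cP'$ that lie within distance $R_1$ of $x$ and in epochs $k-4,\dots,k+4$. Each cell of $\cP'$ belongs to at most
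\[
\kappa=9(2R_1+1)^2
\]
zones. It is essential that $\kappa$ does not depend on $r$.

\begin{proposition}\label{prop:level}
Let $F'$ be a fault set for $\cP'$. Let $F$ contain every cell of $\cP$ whose zone has more than $r$ elements of $F'$. Then each Kraus operator of $\cD$ maps $\Reach_{U(T+4)}(\cP',F')$ into $\Reach_T(\cP,F)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:impl}, it suffices to consider an execution of $\cN$ with properties (a) and (b) of that proposition, followed by $\cD_2$.

\emph{The neighbourhood of a good cell.} Let $(x,k)\notin F$. By the choice of $U$, each epoch in its zone contains a stretch of $(L+2)\Theta$ slots that is free of the zone's faulty cells. Split this stretch into $L+2$ intervals, each calm at every vertex within distance $10$ of $x$. The first and last shield the others, so no register within that distance is suspect in the middle $L$ intervals. Each of these is a round, so Lemma~\ref{lem:live} applies in every such epoch.

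Let $B$ be the set of registers to which the zone's faulty cells are charged, so that $|B|\le br$. The calm intervals in epochs $k-4$ and $k+4$ shield the epochs between them from time $0$ and from all other faults. (If epoch $k+4$ does not exist, there are no later faults.) So in epochs $k-3,\dots,k+3$, only registers of $B$ are corrupted within distance $10$ of $x$. Hence Lemma~\ref{lem:safe} holds for all edges within distance $2$ of $x$, from the quiet stretch of epoch $k-3$ to the end of epoch $k+3$.

Let $Y$ consist of the data and workspace registers in $B$, together with those written by the operations of counters in $B$. Then $|Y|\le 2br=s$.

\emph{Transactions.} Consider a run of an edge $e$ that starts in an epoch $k\ge0$, where $(x,k)\notin F$ for at least one endpoint $x$ of $e$. It ends by epoch $k+1$, or is completed by $\cD_2$, or is disregarded. No adjacent edge is busy during it. So, apart from the honest operations of $e$, the blocks and workspace of $e$ are affected only on $Y$. Lemma~\ref{lem:gadget} applies, and we expand the run as in \eqref{eq:gadget}. We take the factor $A$ as a transaction, dated at the start of the run.

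Such runs on adjacent edges do not overlap in time, so the transactions are disjoint. If $(x,k)\notin F$, then every edge at $x$ has a transaction in epoch $k$, by Lemma~\ref{lem:live}. After rescaling epochs to slots, this gives the firing condition of Definition~\ref{def:exec}.

\emph{Links.} Take consecutive transactions on $x$, in epochs $k_1\le k_2$, and suppose that $(x,k)\notin F$ for all $k_1\le k\le k_2$. Then $k_2\le k_1+1$. Any run at $x$ between them would itself be a transaction. So between the two runs the blocks at $x$ are affected only on the set $Y$ of the cell $(x,k_1)$. The operator that joins the two transactions on $x$ is therefore a combination of terms $\Dec\cdot E\,E''E'\cdot\Enc$, where each of the three Pauli operators has weight at most $\nu$. The code $\mathcal C$ corrects $3\nu$ errors, so each term is a multiple of the identity. The same holds when the second transaction is the final output.

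Thus every unlinked pair on $x$ has a cell $(x,k)\in F$ in which to place its corruption. Lemma~\ref{lem:cut} completes the proof.
\end{proof}

\subsection{Fault Resilience}\label{sec:res}

We now return to continuous time. The system may be coupled to a bath of any finite dimension.

\begin{definition}\label{def:noise}
An \emph{$\ell$-local perturbation of $\cL_\cP$ of strength $\delta$} is a piecewise continuous generator
\[
\widetilde\cL(t)=\cL_{\mathrm{bath}}(t)+\sum_z\cL_z(t).
\]
The Lindbladian $\cL_{\mathrm{bath}}(t)$ acts on the bath alone and is arbitrary. Each $\cL_z(t)$ is a Lindbladian on the bath and a set of at most $\ell$ sites, and each site lies in at most $\ell$ of these sets. The indices $z$ include the edges. We require
\[
\|\cL_z(t)-\cL_z^0\|_\diamond\le\delta,
\]
where $\cL^0_e=\Phi_e-\id$ for an edge $e$, and $\cL_z^0=0$ for all other indices.
\end{definition}

This covers depolarising noise, damping, stray Hamiltonians, and miscalibrated rates or jump operators. Such noise need not assign probabilities to fault sets. We therefore count faults by inclusion--exclusion, as in~\cite{AGP06}.

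Let $\mu$ be a linear map from functions on a set of histories to a normed space. Call a family $(f_a)$ of $\{0,1\}$-valued functions \emph{$\eta$-local} if
\[
\Big\|\mu\Big(\prod_{a\in I}f_a\Big)\Big\|\le\eta^{|I|}\qquad\text{for every index set } I.
\]
A set that depends on the history is $\eta$-local if the indicators of its elements are.

\begin{lemma}\label{lem:local}
Let $(f_a)$ be $\eta$-local, with $\eta\le1$. Let each $g_y$ be a Boolean function of at most $m$ of the $f_a$, which vanishes when fewer than $j$ of them equal $1$. Suppose that each $f_a$ is an argument of at most $\chi$ of the $g_y$. Then $(g_y)$ is $3^m\eta^{j/\chi}$-local.
\end{lemma}

\begin{proof}
By M\"obius inversion, $g_y=\sum_Ic_I\prod_{a\in I}f_a$, where $|c_I|\le2^{|I|}$ and $c_I=0$ for $|I|<j$. So $\sum_I|c_I|\le3^m$. Expand a product of $i$ distinct functions $g_y$. The coefficients have total absolute value at most $3^{mi}$, and each monomial contains at least $ij/\chi$ distinct variables.
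\end{proof}

For a set of sites $Z$, let $\cA(Z)\cG$ be the span of the vectors obtained by applying operators supported on $Z$ to vectors of $\cG$.

\begin{theorem}\label{thm:threshold}
There are constants $c,C,p_0>0$, and for each $\ell$ a constant $\delta_0>0$, such that the following holds. Let $\cP$ be a lattice process on $\Lambda$ that settles in $\cG$ in time $T$. Let $0<\varepsilon<1/2$ and $Q=\log_2(2|\Lambda|T/\varepsilon)$. Then one can efficiently construct a lattice process $\cP^*$ on $O(|\Lambda|Q^c)$ sites, a decoder $\cD^*$, and a time $t_0=O(TQ^c)$. The decoder has depth $O(\log Q)$, and each of its output sites depends on $O(Q^c)$ input sites.

Let $\rho_t$ be the state of the lattice at any time $t\ge t_0$. The initial state of the lattice and bath is arbitrary, and the evolution is any $\ell$-local perturbation of $\cL_{\cP^*}$ of strength at most $\delta_0$.
\begin{enumerate}[(a)]
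\item The state $\cD^*(\rho_t)$ has weight at least $1-\varepsilon$ in $\cG$.
\item Suppose that each location of $\cD^*$ fails independently with probability at most $p\le p_0$, a failed location applying an arbitrary channel. The failed locations determine a set $Z\subseteq\Lambda$ such that
\[
\Pr[I\subseteq Z]\le(2Cp^{1/\kappa})^{|I|}\qquad\text{for all } I\subseteq\Lambda.
\]
Conditioned on the failed locations, the output has weight at least $1-\varepsilon$ in $\cA(Z)\cG$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $r=4\kappa$ and $K=\lceil\log_2Q\rceil$. Put $\cP_K=\cP$ and $T_K=T$, and define $\cP_j=(\cP_{j+1})'$ and $T_j=U(T_{j+1}+4)$. Let $\cP^*=\cP_0$, and let $\cD^*$ be the composition of the $K$ decoders. Give each slot of $\cP_0$ a physical duration $\tau_0$, to be chosen below, and put $t_0=\tau_0T_0$. The bounds on size and time follow because $M$ and $U$ are constants. Since the initial state is arbitrary, it suffices to study the evolution over $[t-t_0,t]$.

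\emph{Histories.} Put $\mathcal V_z=\cL_z-\cL_z^0$. Expand the propagator in its Dyson series, with the $\Phi_e$ and $\mathcal V_z$ as insertions and $\cL_{\mathrm{bath}}-\sum_e\id$ as the free generator. The series converges absolutely. A history is a time-ordered list of insertions. Let $\mu(g)$ be the series with each history weighted by $g$, measured in diamond norm.

Put $f_{z,k}=1$ if $\mathcal V_z$ is inserted in slot $k$, or if $z$ is an edge and $\Phi_z$ is not inserted in slot $k$. We claim that $(f_{z,k})$ is $(\delta\tau_0+e^{-\tau_0})$-local. For each pair $(z,k)$ in a given set, there are two disjoint cases.
\begin{itemize}
\item $\mathcal V_z$ is inserted. We integrate over the time of its first insertion in the slot. The other insertions of this term resum to $\cL_z^0$ before that time and to $\cL_z$ after it.
\item $z$ is an edge and neither $\mathcal V_z$ nor $\Phi_z$ is inserted. This removes the term from the generator during the slot and leaves a factor $e^{-\tau_0}$.
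\end{itemize}
All the remaining propagators are generated by Lindbladians, so they have norm one. The first case thus costs a factor of at most $\delta\tau_0$ and the second a factor $e^{-\tau_0}$, which proves the claim.

\emph{Renormalisation.} Let $F_0$ consist of the cells $(x,k)$ such that $f_{z,k}=1$ for some term $z$ acting on $x$. By Lemma~\ref{lem:local}, it is $\eta_0$-local with
\[
\eta_0=3^\ell(\delta\tau_0+e^{-\tau_0})^{1/\ell}.
\]
Let $F_{j+1}$ consist of the cells whose zones contain at least $2\kappa$ elements of $F_j$. By the same lemma, $F_{j+1}$ is $\eta_{j+1}$-local with $\eta_{j+1}=C\eta_j^2$, for a constant $C\geq1$. Choose $\tau_0$, and then $\delta_0$, so that $C\eta_0\le1/2$. Then $\eta_K\le2^{-2^K}\le\varepsilon/(2|\Lambda|T)$. Expanding the indicator of the event $F_K\ne\emptyset$ by inclusion--exclusion gives
\begin{equation}\label{eq:bad}
\big\|\mu(\mathbf 1[F_K\ne\emptyset])\big\|_\diamond\le(1+\eta_K)^{|\Lambda|T}-1\le\varepsilon .
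\end{equation}

\emph{Part (a).} Each $\mathcal V_z$ is a linear combination of maps that multiply on the left and right by product operators on its sites and the bath. After the bath is traced out, a history therefore contributes a linear combination of operators $|\alpha\rangle\langle\alpha'|$ with $\alpha,\alpha'\in\Reach_{T_0}(\cP_0,F_0)$. Suppose that $F_K=\emptyset$. By Proposition~\ref{prop:level}, applied $K$ times, each Kraus operator of $\cD^*$ maps $\alpha$ and $\alpha'$ into $\cG$. Such histories contribute nothing to the weight outside $\cG$. By \eqref{eq:bad}, the others contribute at most $\varepsilon$.

\emph{Part (b).} Put $Z_0=\emptyset$. Let $Z_{j+1}$ consist of the sites $x$ of $\cP_{j+1}$ such that either
\begin{enumerate}[(i)]
\item at least $2\kappa$ elements of $Z_j$ lie within distance $3R_1$ of $x$, or
\item a location in stage $j+1$ of the decoder fails within distance $R_1$ of $x$.
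\end{enumerate}
We show by induction that after $j$ stages the vectors $\alpha,\alpha'$ lie in $\cA(Z_j)\Reach_{T_j}(\cP_j,F_j)$.

Call a site of $\cP_{j+1}$ crowded if at least $2\kappa$ elements of $Z_j$ lie within distance $R_1$ of it. Split $Z_j$ into the elements within distance $R_1$ of a crowded site, and the rest. Regard operators on the rest as corruptions in the last slot. They add fewer than $2\kappa$ faulty cells to each zone. Since $r=4\kappa$, Proposition~\ref{prop:level} still applies with $F=F_{j+1}$.

For operators on the first part, and for failed locations, dilate this stage of the decoder to a unitary circuit and commute them to the end. They become operators on discarded qubits and on their light cones. By (i) and (ii), these light cones lie in $Z_{j+1}$. This completes the induction, and the weight bound follows from \eqref{eq:bad} with $Z=Z_K$.

Finally, apply Lemma~\ref{lem:local} to the probability distribution of the failures, noting that $(6R_1+1)^2\le\kappa$. Suppose that $Z_j$ is $p_j$-local. After increasing $C$ if necessary, the sets defined by (i) and (ii) are $Cp_j^2$-local and $Cp^{1/\kappa}$-local respectively. They are independent, so we may take $p_{j+1}=Cp_j^2+Cp^{1/\kappa}$. If $4C^2p^{1/\kappa}\le1$, this stays below $2Cp^{1/\kappa}$.
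\end{proof}

\begin{remark}
{\normalfont If the perturbation is time-independent and there is no bath, Theorem~\ref{thm:threshold} applies to every steady state, since a steady state can be taken as the initial state. The steady state can be made unique by adding weak depolarising noise to each site and counting it as part of $\delta$. The jump operators then generate the full matrix algebra, so the semigroup is irreducible~\cite{Evans77}. The time $t_0$ concerns the decoded output. We do not bound the mixing time of the whole lattice. $\blacksquare$}
\end{remark}

\section{Dissipative Quantum Computation}\label{sec:dqc}

It remains to find a lattice process that settles on the output of a circuit. The process must keep recomputing, since this is how it forgets its initial state. It must also have a finished result available at every moment. We achieve both by alternating between two output buffers.

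For use in Section~\ref{sec:dqe}, we allow part of the circuit to be repeated many times. Let
\[
|\psi\rangle=V'W^JV|0\rangle^{\otimes N},
\]
where $V$, $W$ and $V'$ are unitary $\mathsf G$-circuits. Let $S$ be the sum of their gate counts, $N$ and $\log_2(J+2)$. An ordinary circuit is the case $J=0$.

The process has two $N$-qubit \emph{buffers}, labelled $0$ and $1$, and $2N+1$ \emph{label bits}. Each of these qubits lies on its own site. Let $\cG_\psi$ be spanned by the vectors in which the label bits have definite values, and every buffer named by at least one label bit is in the state $|\psi\rangle$.

\begin{lemma}\label{lem:top}
There is a lattice process on $O(S^2)$ sites that settles in $\cG_\psi$ in time $O((J+1)S^2)$.
\end{lemma}

\begin{proof}
Use one thread without guards. It has a work register, a classical index $j\in\{0,\dots,J+1\}$ and a classical bit $\beta$. In each lap it measures $j$ and $\beta$, and does the following.
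\begin{itemize}
\item If $j=0$, it resets the work register and applies $V$.
\item If $1\le j\le J$, it applies $W$.
\item If $j=J+1$, it applies $V'$ and swaps the work register with buffer $\beta$. It then sets the label bits to $\beta$ one at a time, and flips $\beta$.
\end{itemize}
It then increases $j$ modulo $J+2$. This takes $O(S)$ steps. Each buffer qubit and label bit is used in just one step, a controlled swap. We place it at the point of that step, so that it is never moved during transport.

Lemma~\ref{lem:layout}, with one vertex and $M=O(S)$, gives a thread of length $O(S^2)$ on $O(S^2)$ sites. By Lemma~\ref{lem:thread} it is legal after $O(S^2)$ slots. Each lap then takes $O(S^2)$ slots. Within $2(J+2)+1$ further laps it has gone through a whole cycle $j=0,\dots,J+1$. At that point all label bits name a buffer that holds $|\psi\rangle$. From then on it overwrites only a buffer that no label bit names, and it changes label bits only when both buffers hold $|\psi\rangle$. So the state remains in $\cG_\psi$.
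\end{proof}

To \emph{read out}, we apply $\cD^*$, measure the label bits, and keep the buffer named by their majority.

\begin{theorem}\label{thm:dqc}
Let $Q=\log(S(J+1)/\varepsilon)$. There is a time-independent, nearest-neighbour Lindbladian on a square lattice of $O(S^2Q^c)$ sites, with fixed local dimension and unit rates, and a time $t_0=O((J+1)S^2Q^c)$, with the following properties. They hold for every initial state, every $\ell$-local perturbation of strength at most $\delta_0$, and every $t\ge t_0$.
\begin{enumerate}[(a)]
\item Reading out at time $t$ gives a state $\omega$ with $\langle\psi|\omega|\psi\rangle\ge1-\varepsilon$.
\item Suppose that $|\psi\rangle$ lies in a tensor product of LDPC codes, of lengths $n_i$ and distances $d_i$, that covers all $N$ qubits. There is a constant $p_1>0$, depending only on the LDPC bounds, for which the following holds. If each location of the readout circuit fails independently with probability at most $p\le p_1/2$, then after ideal minimum-weight recovery
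\[
\langle\psi|\omega|\psi\rangle\ge1-\varepsilon-O\Big(\sum_in_i\,(p/p_1)^{d_i/2\kappa}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:threshold} to the process of Lemma~\ref{lem:top}. Part (a) is immediate.

For (b), count the label measurements among the locations of the last stage, and put $p'=2Cp^{1/\kappa}$. The set $Z$ contains more than $N$ label bits with probability at most $2^{2N+1}p'^{\,N+1}\le(4p')^{N+1}$. If it does not, the majority value is held by a label bit outside $Z$. The chosen buffer is then in the span of the vectors $E|\psi\rangle$, where $E$ acts on the positions that $Z$ meets in either buffer.

This set of positions is $2p'$-local. By Lemma~\ref{lem:ldpc}, every error on it is corrected, except with probability $O(\sum_in_i(2p'/q_*)^{d_i/2})$. When every such error is corrected, each Kraus operator of the recovery maps the whole span to multiples of $|\psi\rangle$. Choose $p_1$ small enough and use $d_i\le N$.
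\end{proof}

The significance of Theorem~\ref{thm:dqc} is twofold.
\begin{enumerate}[(a)]
\item The tolerated noise is constant, where the guarantee of~\cite{PRC25} is $O(1/(NS^3\log S))$. There is no conflict with the negative result of that paper, which concerns the particular Lindbladian of~\cite{VWC09}.
\item For a decision problem, no noiseless quantum operation is needed. End the circuit by encoding each qubit in a surface code of distance $O(\log(N/\varepsilon))$, and decode $X$ and $Z$ errors separately. Measuring a block in the computational basis and decoding classically then gives the same statistics as ideal recovery followed by a logical measurement. So every problem in BQP can be solved by waiting for a polynomial time, or any longer time, and running a noisy circuit of depth $O(\log\log(S/\varepsilon))$.
\end{enumerate}

\section{Dissipative Quantum Eigensolver for Stabiliser-Encoded Hamiltonians}\label{sec:dqe}

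Let $H$ be an $n$-qubit Hamiltonian, given as a real combination of $m$ non-identity Pauli operators. Let $h$ be the sum of the absolute values of the coefficients. Let $\Pi_0$ be the ground space projector, and let $g$ be a known lower bound on the gap above the ground space. We call $H$ \emph{stabiliser-encoded} with distance $d$ if its ground space lies in an LDPC code of distance $d$. This includes the setting of~\cite{PRC25}.

DQE repeats a measurement until it sees a long sequence of successes, and this can take exponentially many attempts. We first put it in the form required by Section~\ref{sec:dqc}, using only polynomial space.

\begin{lemma}\label{lem:dqe}
For each $\varepsilon>0$ one can construct a state $|\psi\rangle=V'W^JV|0\rangle^{\otimes N}$, with $S=\poly(n,m,h/g,\log\frac1\varepsilon)$, whose first $n$ qubits have ground space overlap at least $1-3\varepsilon$.
\end{lemma}

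\begin{proof}
We use the approximate ground state projector $K_H=(I-H/h)/2$ of~\cite[Lemma 12]{Cubitt23}. It is a convex combination of signed Pauli operators, so it is the success operator of a measurement circuit of polynomial size~\cite{CW12}. Its eigenvalues are nonnegative. The largest lies in $[1/2,1]$ because $H$ is traceless, and the next is smaller by a factor of at most $1-g/2h$.

An \emph{attempt} prepares a maximally entangled state of the system and a reference, and performs this measurement coherently
\[
u=\big\lceil(h/g)\ln(2^n/\varepsilon)\big\rceil
\]
times. It succeeds if every measurement succeeds and a fair coin shows heads. The success probability $q$ lies in $[q_0,1/2]$, where $q_0=2^{-n-2u-1}$. On success, the weight outside the ground space is at most $2^n(1-g/2h)^{2u}\le\varepsilon$. Approximate the attempt over $\mathsf G$ to accuracy a small multiple of $\varepsilon q_0$, at polynomial cost by the Solovay--Kitaev theorem. Then $q\in[q_0/2,3/4]$, and the conditional weight is at most $2\varepsilon$.

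Write $q=\sin^2\theta$. Amplitude amplification does not change the state conditioned on success. If the number of iterations is uniform on $\{0,\dots,J-1\}$ and $J\ge1/\sin2\theta$, it succeeds with probability at least $1/4$~\cite[Lemma 2]{BBHT98}. Since $\sin2\theta\geq\sqrt q$, a power of two $J$ with $\log J=O(n+u)$ suffices.

The circuit $V$ makes $O(\log\frac1\varepsilon)$ attempts in parallel, and prepares for each a uniform superposition of iteration numbers. The circuit $W$ applies one iteration to each attempt whose number exceeds a shared counter, and increments that counter. Only the reflections need to be controlled, so $W$ is exact over $\mathsf G$. The circuit $V'$ swaps the first successful copy into the first $n$ qubits. All copies fail with probability at most $\varepsilon$.
\end{proof}

\begin{theorem}\label{thm:dqe}
For each $H$ and $\varepsilon>0$ one can efficiently construct a time-independent, nearest-neighbour Lindbladian on a square lattice of $\poly(n,m,h/g,\log\frac1\varepsilon)$ sites, with fixed local dimension and unit rates, and a time $t_0$, with the following properties. They hold for every initial state, every $\ell$-local perturbation of strength at most $\delta_0$, and every $t\ge t_0$.
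\begin{enumerate}[(a)]
\item Reading out at time $t$ gives an $n$-qubit state $\omega$ with $\tr(\Pi_0\omega)\ge1-\varepsilon$.
\item Suppose that $H$ is stabiliser-encoded with distance $d$, and that the readout circuit has failure rate $p\le p_1/2$. Then after ideal recovery of the code,
\begin{equation}\label{eq:main}
\tr(\Pi_0\omega)\ge1-\varepsilon-O\big(n\,(p/p_1)^{d/2\kappa}\big).
\end{equation}
\end{enumerate}
In general $t_0$ is exponential in $\poly(n,m,h/g,\log\frac1\varepsilon)$. If a polynomial-size circuit is known that prepares a state with ground space overlap $1-\varepsilon/10$, then $t_0$ can be taken polynomial.
\end{theorem}

\begin{proof}
Take $|\psi\rangle$ from Lemma~\ref{lem:dqe}, or from the given circuit, with $\|(I-\Pi_0)\psi\|^2\le\varepsilon/10$. For any state $\omega$ of the whole buffer, the triangle inequality gives
\begin{equation}\label{eq:tri}
1-\tr(\Pi_0\omega)\le2\|(I-\Pi_0)\psi\|^2+2\big(1-\langle\psi|\omega|\psi\rangle\big).
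\end{equation}
Part (a) follows from Theorem~\ref{thm:dqc}(a), applied with error $\varepsilon/10$. The lattice has polynomial size because it depends on $J$ only through $\log J$.

For (b), append two Clifford circuits to $V'$. The first copies the syndrome of the $n$ system qubits into ancillas, and applies a Pauli operator with that syndrome. This puts the system exactly in the code space, and does not decrease its ground space overlap. The second encodes each remaining qubit in a surface code. Choose its distance to be $O(\log(N/\varepsilon))$, so that these blocks contribute at most $\varepsilon/10$ to the bound of Theorem~\ref{thm:dqc}(b). That bound and \eqref{eq:tri} give \eqref{eq:main}. The surface code blocks are discarded, so their recovery need not actually be performed.
\end{proof}

Equation \eqref{eq:main} should be compared with \eqref{eq:prc}, which comes from Theorem 3 of~\cite{PRC25}. Both describe the state after an ideal final recovery.
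\begin{enumerate}[(a)]
\item \emph{Threshold.} A geometrically local code in $D$ dimensions has $d=O(n^{1-1/D})$~\cite{BT09}. So the noise rate allowed in \eqref{eq:prc} is $O(n^{-1/D})$. The rates allowed in \eqref{eq:main} are constants.
\item \emph{Exponent.} The exponent in \eqref{eq:prc} is $O(d^2/n)$, which is bounded for every two-dimensional code. The exponent in \eqref{eq:main} is linear in $d$.
\item \emph{Control.} The process needs no initialisation, stopping rule or noiseless classical computation while it runs, and the noise need not be depolarising. With an external clock, bounds like \eqref{eq:main} follow from fault-tolerant state preparation~\cite{CFG24}. What is new here is that a fixed Lindbladian achieves the bound at every late time.
\item \emph{Overhead.} The aim in~\cite{PRC25} is to avoid fault-tolerance overhead, and our result does not do so. However, an operator of weight less than $d$ that commutes with the stabilisers acts as a scalar on the code space. So if the terms of $H$ commute with the stabilisers and have bounded weight, either $d$ is bounded or $H$ is constant on the code space. A nontrivial problem with growing distance needs terms of growing weight, which Theorem~\ref{thm:dqe} allows.
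\end{enumerate}

\section{Discussion and Outlook}

We have shown that time-independent local dissipation in two dimensions can compute, and can prepare ground states, from any initial state and under general noise of constant strength. The protection comes from error correction built into the jump operators. Together with~\cite{PRC25}, this shows that dissipation does not by itself make a computation robust, but that it can replace the controller on which fault tolerance usually relies.

The constants in our construction are very poor, and we have not tried to optimise them. The process of Lemma~\ref{lem:top} is sequential and uses area quadratic in the circuit size. Theorem~\ref{thm:threshold} would transfer any more efficient settling process with only polylogarithmic loss. The readout is a clocked circuit whose gates have polylogarithmic range. It would be better to have the answer appear directly on a few physical sites.

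Three structural questions remain open. The first is whether the Lindbladian can be made translation invariant, perhaps by combining our asynchronous simulation with the self-correcting coordinates of~\cite{DST26}. The second is whether one dimension suffices. We use the second dimension in Lemma~\ref{lem:layout}, to ensure that a faulty site meets only $O(1)$ threads. The third is whether the state of the whole lattice can be made to mix in polynomial time under every weak perturbation.

\begin{thebibliography}{99}
\bibitem{AB08} D. Aharonov and M. Ben-Or. Fault-tolerant quantum computation with constant error rate. \emph{SIAM J. Comput.} 38, 1207 (2008).
\bibitem{AGP06} P. Aliferis, D. Gottesman and J. Preskill. Quantum accuracy threshold for concatenated distance-3 codes. \emph{Quantum Inf. Comput.} 6, 97 (2006).
\bibitem{VWC09} F. Verstraete, M. M. Wolf and J. I. Cirac. Quantum computation and quantum-state engineering driven by dissipation. \emph{Nature Phys.} 5, 633 (2009).
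\bibitem{Kraus08} B. Kraus, H. P. B\"uchler, S. Diehl, A. Kantian, A. Micheli and P. Zoller. Preparation of entangled states by quantum Markov processes. \emph{Phys. Rev. A} 78, 042307 (2008).
\bibitem{Cubitt23} T. S. Cubitt. Dissipative ground state preparation and the dissipative quantum eigensolver. arXiv:2303.11962 (2023).
\bibitem{PRC25} J. Purcell, A. Rajput and T. Cubitt. Fault-resilience of dissipative processes for quantum computing. arXiv:2502.20374 (2025).
\bibitem{ZRR25} E. Zapusek, I. Rojkov and F. Reiter. Scaling quantum algorithms via dissipation: avoiding barren plateaus. arXiv:2507.02043 (2025).
\bibitem{DCST26} G. D\"unnweber, J. I. Cirac, G. Styliaris and R. Trivedi. The computational complexity of translation invariant quantum systems. arXiv:2612.05978 (2026).
\bibitem{CLMP15} T. S. Cubitt, A. Lucia, S. Michalakis and D. P\'erez-Garc\'ia. Stability of local quantum dissipative systems. \emph{Commun. Math. Phys.} 337, 1275 (2015).
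\bibitem{BDL24} S. Balasubramanian, M. Davydova and E. Lake. A local automaton for the 2D toric code. \emph{Quantum} 10, 2125 (2026).
\bibitem{SBL26} N. Selub, A. Bhardwaj and E. Lake. Local decoders for fault-tolerant quantum computation and translation-invariant stabilizer codes. arXiv:2609.11457 (2026).
\bibitem{PHP26} C. A. Pattison, J. Haah and J. Preskill. Fault-tolerant quantum processor with minimal external control. arXiv:2611.23919 (2026).
\bibitem{DST26} G. D\"unnweber, G. Styliaris and R. Trivedi. Quantum memory and autonomous computation in two dimensions. arXiv:2601.20818 (2026).
\bibitem{DOA26} N. Drechsler, Y. Oreg and D. Aharonov. Autonomous quantum memories from classical stochastic processes. arXiv:2610.05589 (2026).
\bibitem{Cirelson78} B. S. Cirel'son. Reliable storage of information in a system of unreliable components with local interactions. \emph{Lecture Notes in Math.} 653, 15 (1978).
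\bibitem{Gacs01} P. G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103, 45 (2001).
\bibitem{Dijkstra74} E. W. Dijkstra. Self-stabilizing systems in spite of distributed control. \emph{Commun. ACM} 17, 643 (1974).
\bibitem{Lynch81} N. A. Lynch. Upper bounds for static resource allocation in a distributed system. \emph{J. Comput. Syst. Sci.} 23, 254 (1981).
\bibitem{CFG92} J.-M. Couvreur, N. Francez and M. G. Gouda. Asynchronous unison. \emph{Proc. 12th ICDCS}, 486 (1992).
\bibitem{Evans77} D. E. Evans. Irreducible quantum dynamical semigroups. \emph{Commun. Math. Phys.} 54, 293 (1977).
\bibitem{CW12} A. M. Childs and N. Wiebe. Hamiltonian simulation using linear combinations of unitary operations. \emph{Quantum Inf. Comput.} 12, 901 (2012).
\bibitem{BBHT98} M. Boyer, G. Brassard, P. H{\o}yer and A. Tapp. Tight bounds on quantum searching. \emph{Fortschr. Phys.} 46, 493 (1998).
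\bibitem{BT09} S. Bravyi and B. Terhal. A no-go theorem for a two-dimensional self-correcting quantum memory based on stabilizer codes. \emph{New J. Phys.} 11, 043029 (2009).
\bibitem{CFG24} M. Christandl, O. Fawzi and A. Goswami. Fault-tolerant quantum input/output. arXiv:2408.05260 (2024).
\bibitem{CMH20} M. Christandl and A. M\"uller-Hermes. Fault-tolerant coding for quantum communication. arXiv:2009.07161 (2020).
\bibitem{KP13} A. A. Kovalev and L. P. Pryadko. Fault tolerance of quantum low-density parity check codes with sublinear distance scaling. \emph{Phys. Rev. A} 87, 020304 (2013).
\bibitem{Gottesman14} D. Gottesman. Fault-tolerant quantum computation with constant overhead. \emph{Quantum Inf. Comput.} 14, 1338 (2014).
\end{thebibliography}

\appendix
\section{Background and Notation}\label{app}

\subsection{Notation}

We write $\|\cdot\|_\diamond$ for the diamond norm. It is submultiplicative and equals one on channels. The \emph{weight} of a state in a subspace is its expectation value of the projector onto that subspace. The span of the Kraus operators of a channel does not depend on the Kraus representation, so neither does $\Reach_T$.

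A $\mathsf G$-circuit may use ancillas that start in $|0\rangle$ and are discarded at the end. The swap, Toffoli and controlled-swap gates have exact $\mathsf G$-circuits. So does measurement in the computational basis, by copying to an ancilla. A gate conditioned on a measured bit is also exact: conditionally swap its operands into ancillas, apply the gate there, and conditionally swap back. Hence every rule in this paper has an exact $\mathsf G$-circuit, and the simulation can be iterated without approximation error. Classical variables are stored in binary, and unused bit patterns are read as a fixed valid value.

\subsection{Stabiliser Codes}

The ideal decoder of a stabiliser code measures the syndrome, applies a minimum-weight correction, and inverts the encoding. If a Pauli operator $E$ has weight less than half the distance, then $\Dec\cdot E\cdot\Enc$ is a multiple of the identity.

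We use the correctness theorem for concatenated codes in the following form.

\begin{lemma}[\textbf{\cite{AGP06}}]\label{lem:agp}
Let $2^k>\nu$, and consider the Steane code concatenated $k$ times, with its recursive ideal decoder. Every $\mathsf G$-circuit can be compiled into a finite circuit on blocks of this code, made of $\mathsf G$-gates, single-qubit measurements and noiseless classical feed-forward. The compiled circuit begins with an error correction on each input block. Suppose that it suffers at most $\nu$ faults. Then, for any input:
\begin{enumerate}[(i)]
\item The compiled circuit followed by ideal decoding has the same effect as the (possibly faulty) initial error corrections, followed by ideal decoding, followed by the original circuit.
\item The initial error correction does not change the decoded state of an error-free code block.
\end{enumerate}
\end{lemma}

Part (i) is the statement that good extended rectangles are correct, together with the fact that a bad level-$k$ extended rectangle contains at least $2^k$ faults. Part (ii) is the same statement for an identity gate with a fault-free leading error correction. Since the number of faults is bounded, ancilla verification needs only a bounded number of attempts. Moving qubits into and out of a concatenated code one at a time, as in Lemma~\ref{lem:gadget}, and decoding level by level with noisy gates, as in Theorem~\ref{thm:threshold}(b), are known techniques; see~\cite{CMH20,CFG24}.

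A family of stabiliser codes is \emph{LDPC} if the weight of each generator, and the number of generators acting on each qubit, are bounded by a constant. Geometrically local codes, including the surface code, are LDPC.

\begin{lemma}[\textbf{\cite{KP13}; Theorem 3 of \cite{Gottesman14}}]\label{lem:ldpc}
For each LDPC family there is a constant $q_*>0$ with the following property. Let $Z$ be a random set of qubits of a code of length $n$ and distance $d$. Suppose that $\Pr[I\subseteq Z]\le q^{|I|}$ for all $I$, where $q\le q_*/2$. Then, except with probability $O(n(q/q_*)^{d/2})$, minimum-weight recovery corrects every Pauli error supported on $Z$.
\end{lemma}

\end{document}
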